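\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\W{{\mathcal W}}
\def\re{{\rm Re}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{\bf Charged Sectors and the Twist Spectrum of Two-Dimensional Conformal Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a two-dimensional Conformal QFT with central charge $c>1$ whose chiral observables are generated by the stress-energy tensor. The lightcone bootstrap predicts that the chiral weights of its primaries, unless all zero, are dense in $[\frac{c-1}{24},\infty)$, and that below this threshold they come arbitrarily close to certain explicit ``double-twist'' values. We prove this for conformal nets, assuming neither modular invariance nor a twist gap.

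The proof starts from Weiner's observation that the energy of a charged sector is controlled by local operators. We use it to show that the closure of the set of weights is stable under the fusion of Virasoro sectors, and to compute this fusion for every $c>1$.
\end{abstract}

\section{Introduction}

A basic problem of Conformal Quantum Field Theory is to decide which scaling dimensions can occur together. In two dimensions it concerns the weights $(h,\bar h)$ of the primaries, the joint lowest weight vectors of the two Virasoro algebras. One calls $|h-\bar h|$ the spin and $2\min(h,\bar h)$ the twist.

For rational theories much is known. At the other extreme are the theories with $c>1$ that have no conserved currents besides those built from the stress-energy tensor. They are believed to be generic. To our knowledge no nontrivial one has been rigorously constructed, so information about them has to come from general principles.

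The lightcone bootstrap \cite{FKPS,KZ} predicts that twists add at large spin. In two dimensions the stress-energy tensor has twist zero and changes this rule. The corrected rule was derived heuristically by Kusuki \cite{Ku} and by Collier, Gobeil, Maxfield and Perlmutter \cite{CGMP}, from the crossing kernel of Ponsot and Teschner \cite{PT}. Write $c=1+6Q^2$, $Q=b+b^{-1}$ with $|b|\geq1$, and $h=\alpha(Q-\alpha)$. Suppose that the nontrivial primaries have twists bounded away from zero, and that two of them have parameters $\alpha_1,\alpha_2$. Then the weights $h$ should approach each real value
$$\alpha=\alpha_1+\alpha_2+n/b<Q/2\qquad(n=0,1,\dots),$$
and they should be dense above the threshold $Q^2/4=\frac{c-1}{24}$.

Rigorous double-twist theorems were obtained by Pal, Qiao and Rychkov \cite{PQR} and by van Rees \cite{vR}. They need a twist gap for the quasi-primary fields, which a two-dimensional stress-energy tensor rules out. If the partition function is modular invariant, then the weights accumulate at the threshold \cite{CLWY,PQR} and are dense above it, with known asymptotic multiplicities \cite{PQvR}. But modular invariance is an extra assumption, lost already on passing to the fixed points of a finite symmetry group. Nor do those arguments produce the values below the threshold.

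We shall prove, from locality and covariance, that the closure of the set of weights contains the whole half-line and all the double-twist values (Theorem \ref{main}). The rule can be iterated, so it gives the multi-twist values too. The bound $\frac{c-1}{12}$ on the twist gap follows without modular invariance (Corollary \ref{spin}). The predictions of \cite{CGMP} go further than our result in two respects. We say nothing about the asymptotics of structure constants, and we do not exclude that an isolated double-twist value is attained exactly, by finitely many primaries.

We build on Weiner's proof \cite{W06} that charged sectors have positive energy. He cuts a vector field at its double zeros and thereby writes a global one-parameter group as a product of local unitaries. It follows that information on the spectrum passes to any representation that is known locally. Now move two local operators far apart along one lightray. On the observables of the other lightray the resulting state converges locally to a product of states in the sense of superselection theory (cf.\ \cite{Fr}). Hence the weights in the product of two sectors must be approximated by weights of the theory.

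The difficulty is that one then has to know this product. For $c=1$ fusion rules were studied in \cite{RT}. For $c>1$ one meets infinite statistics \cite{Re,Ca}, so the product cannot be expected to be a direct sum, and the methods for finite index do not apply. Here Weiner's theorem enters a second time: the product has positive energy. Using smeared primary fields, in the spirit of Wassermann \cite{Wa}, we deduce that the vacuum conformal block is the Laplace transform of a positive measure on a half-line, and that this measure determines the product.

We then compute the measure, working upwards from the bottom of its support. The tool is the monodromy of a degenerate field, as in Teschner's shift equations \cite{Te} and in the open Verlinde lines of \cite{Ga}. The answer is, up to normalization, the vacuum kernel of \cite{PT,CGMP}. For $c>25$ crossing transformations of conformal blocks have been constructed by probabilistic methods, see \cite{BGKRX} and the references there. We do not use these results, and our argument covers all $c>1$.

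The next section collects the known facts that will be needed.

\section{Preliminaries}

\subsection{Virasoro nets and their representations}

Throughout, $c=1+6Q^2$ and $Q=b+b^{-1}>0$, with $b\geq1$ if $c\geq25$ and $|b|=1$ otherwise. Thus $Q/2\leq\re b$. We put $\NN=\{0,1,\dots\}$ and
$$h(p)=Q^2/4-p^2 .$$
Positive weights are written as $h_j=h(p_j)$ with $p_j\in[0,Q/2)\cup i\RR$; the parameter of the Introduction is $\alpha_j=Q/2-p_j$. Set
\begin{equation}\label{D}
q_n=p_1+p_2-\frac Q2-\frac nb,\qquad
D(h_1,h_2)=\{h(q_n):n\in\NN,\ q_n\in(0,\infty)\}.
\end{equation}
This is a finite subset of $(0,Q^2/4)$. It is empty unless $p_1,p_2$ are real, and for $c\leq25$ only $n=0$ can contribute.

For $h\geq0$ let $\H_h$ be the Hilbert space of the irreducible unitary Virasoro module with lowest weight vector $v_h$, and let $\Omega=v_0$. We write $N=L_0-h$ for the level and $P_n$ for its spectral projections. With $C$ depending only on $c$,
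\begin{equation}\label{linear}
\|L_ju\|\leq C(1+|j|)^{3/2}\|(1+L_0)u\| .
\end{equation}
For a real smooth function $k$ on $S^1$ the operator $T(k)=\sum\hat k_jL_j$ is essentially selfadjoint on the finite energy vectors, and $e^{iT(k)}$ preserves $C^\infty(L_0)$ \cite{GW,BS}. The {\bf Virasoro net} $\A$ assigns to an interval $I\subset S^1$ the von Neumann algebra on $\H_0$ generated by the $e^{iT(k)}$ with $k$ supported in $I$. It satisfies Haag duality, $\A(I)'=\A(I')$, where $I'$ is the interior of the complement of $I$.

Representations are understood to be locally normal and to act on separable spaces. The formula $\pi_h(e^{iT(k)})=e^{iT(k)}$ defines a representation on $\H_h$, and $v_h$ is cyclic for every $\pi_h(\A(I))$ \cite{BS,W17}. By Weiner's positivity theorem \cite{W06} and \cite[Prop.\ 2.1]{Ca}, there are no other irreducible representations. By \cite[Prop.\ 56]{KLM}, every representation therefore has the form
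\begin{equation}\label{dint}
\int^\oplus_{[0,\infty)}\pi_h\otimes 1_{\K_h}\,dm(h).
\end{equation}
In particular it carries operators $L_n$ satisfying (\ref{linear}).

The following is the form in which we need the cutting construction of \cite{W06}; compare \cite[Sect.\ 3]{MTW}.

\begin{lemma}\label{cut}
Given $s\in\RR$, there are unitaries $x_1,\dots,x_r$, each localized in an interval as short as we wish, such that $e^{isL_0}=\pi(x_1)\cdots\pi(x_r)$ in every representation $\pi$.
\end{lemma}
\begin{proof}
By (\ref{dint}) it suffices to treat all the $\pi_h$. Cut $k^\pm=1\pm\cos n\theta$ at its double zeros into $n$ pieces $k^\pm_j$. By \cite{CW} and \cite[Sect.\ 2.2]{W06}, the $T(k_j^\pm)$ are selfadjoint, and are strong resolvent limits of operators $T(k)$ with $k$ smooth and supported near the corresponding arc. In the vacuum they are affiliated to the algebras of these arcs, which for a fixed sign are disjoint. Hence on $\H_h$
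$$e^{iaT(k^\pm)}=\prod_j\pi_h\big(e^{iaT(k_j^\pm)}\big).$$
With $\gamma=\frac c{24}(n-\frac1n)$, the operators $T(k^\pm)/n+\gamma$ generate two opposite unipotent subgroups in a representation of $\widetilde{\rm SL}(2,\RR)$ whose rotations are generated by $L_0/n+\gamma$. These two subgroups generate the group.
\end{proof}

Let $\sigma_1,\sigma_2$ be representations and $I_1,I_2$ intervals with disjoint closures. Choose unitaries $w_j:\H_0\to\H_{\sigma_j}$ intertwining the actions of $\A(I_j')$. The {\bf product} $\sigma_1\boxtimes\sigma_2$ of superselection theory \cite{FRS} is the representation $\rho$ on $\H_0$ with
\begin{equation}\label{product}
\rho=w_1^*\sigma_1(\cdot)w_1\ \text{ on }\A(I_2'),\qquad
\rho=w_2^*\sigma_2(\cdot)w_2\ \text{ on }\A(I_1').
\end{equation}
Its class does not depend on the choices, and it is distributive over direct sums.

\subsection{Conformal blocks}

We recall some algebraic facts from \cite{BPZ}; see also \cite{ILT}. No convergence of Virasoro blocks is assumed.

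If the Verma module of weight $h'\in\CC$ is irreducible, there is a unique formal series $V=V^{h',h}_d(z)$ of maps into it from the Verma module of weight $h$ such that
$$[L_n,V(z)]=\big(z^{n+1}\partial_z+(n+1)dz^n\big)V(z),\qquad \langle v_{h'},V(z)v_h\rangle=z^{h'-d-h}.$$
For the irreducible vacuum module one has $V_h^{h,0}$ and $V_h^{0,h}$, which are adjoint to each other at $z=1$.

Fix $h_1,h_2>0$. We use two kinds of blocks with weights $h_1,h_2,h_2,h_1$ at $0,z,1,\infty$. The first, multiplied by $z^{h_1+h_2}$, is
$$\F_h(z)=\sum_nF_n(h)z^{h+n},\qquad F_n(h)=\|P_nV^{h,h_1}_{h_2}(1)v_{h_1}\|^2 .$$
The value $h=0$ is allowed only if $h_1=h_2$. We have $F_0=1$, and $F_n$ extends from $h>0$ to a rational function with poles only at the {\it Kac weights} $h(\frac12(rb+s/b))$, $r,s\geq1$. The second is the vacuum block in the crossed channel,
\begin{align*}
G(z)&=(1-z)^{-2h_2}\sum_ng_n(1-z)^n,\\
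g_n&=\langle P_nV^{0,h_1}_{h_1}(1)v_{h_1},P_nV^{0,h_2}_{h_2}(1)v_{h_2}\rangle .
\end{align*}
Each $g_n$ is continuous in $(c,h_1,h_2)$.

Let $\beta\in\{b,b^{-1}\}$ and $\delta=-\frac12-\frac34\beta^2$. We write $\psi(y)$ for any of the degenerate fields $V_\delta^{h(p\pm\beta/2),h(p)}(y)$, normalized with a power of $-y$ in place of $y$. Consider a block, in any channel, with weights $h_0,\delta,h_2,h_2,h_1$ at $0,y,z,1,\infty$ and with such a field at $y$. It is a formal solution of
\begin{multline}\label{bpz}
\Big[\beta^{-2}\partial_y^2-\Big(\frac1y+\frac1{y-1}\Big)\partial_y+\frac{z(z-1)}{y(y-1)(y-z)}\partial_z+\frac{h_0}{y^2}\\
+\frac{h_2}{(y-z)^2}+\frac{h_2}{(y-1)^2}+\frac{h_1-h_0-2h_2-\delta}{y(y-1)}\Big]\Phi=0 .
\end{multline}
As maps from weight $h(p)$ to weight $h(q)$,
\begin{equation}\label{braid}
V_{h_2}^{h(q),h(p+\beta/2)}(z)\,\psi(y)=\sum_\pm B(p,\pm q)\,\psi(y)\,V_{h_2}^{h(\beta/2\pm q),h(p)}(z),
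\end{equation}
$$B(p,q)=\frac{\Gamma(1-2\beta p)\,\Gamma(2\beta q)}{\prod_\pm\Gamma(\frac12-\beta p+\beta q\pm\beta p_2)},$$
provided that the intermediate Verma modules are irreducible and the numerators are finite. Here each matrix element on the left converges for $|y/z|<1$, each one on the right converges for $|y/z|>1$, and the equality means analytic continuation along $y/z<0$. Between lowest weight vectors this is Gauss' connection formula. The other matrix elements follow by applying the same differential operator to both sides.

The double gamma function $\Gamma_b$ is meromorphic, has no zeros and depends continuously on $b$. Its poles, counted with multiplicity, are $-mb-n/b$ with $m,n\in\NN$. For both values of $\beta$,
\begin{equation}\label{shift}
\Gamma_b(x+\beta)=\sqrt{2\pi}\,\beta^{\beta x-1/2}\,\Gamma_b(x)/\Gamma(\beta x).
\end{equation}

\subsection{Two-dimensional nets}

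Identify each lightray with $S^1\setminus\{-1\}$. A {\bf two-dimensional conformal net} \cite{KL,MTW} assigns von Neumann algebras $\B(I\times J)$, on a separable Hilbert space $\H$, to products of bounded intervals of the two lightrays. Let $c$ be its left central charge. We need only the following standard properties.

\begin{itemize}
\item[(a)] $\B$ is isotonous, and $\B(I_1\times J_1)$ commutes with $\B(I_2\times J_2)$ if $I_1<I_2$ and $J_1>J_2$.
\item[(b)] The left diffeomorphisms give a representation $\pi$ of $\A$ on $\H$ with $\pi(\A(I))\subset\B(I\times J)\subset\pi(\A(I'))'$.
\item[(c)] The universal cover of the right M\"obius group has a positive energy representation, with conformal Hamiltonian $\bar L_0$, that commutes with $\pi$. Its translations $\bar U(t)$ carry $\B(I\times J)$ to $\B(I\times(J+t))$.
\item[(d)] The vacuum $\Omega$ is annihilated by $L_0$ and $\bar L_0$, and is cyclic for every $\B(I\times J)$.
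\end{itemize}

We identify $\H_0$ with the subrepresentation of $\pi$ generated by $\Omega$. The net has {\bf no extra left currents} if $\ker\bar L_0=\H_0$. A twist gap implies this condition. If $L_0$ is diagonalizable, then $\pi$ is a direct sum of representations $\pi_h$, and we call the $h$ that occur the {\bf left weights}.

\section{Proof of the Fusion Rules}

We first construct the primary field that creates $\H_h$ from the vacuum as a closed local operator. A subexponential energy bound will be enough.

\begin{lemma}\label{bound}
For $h>0$ we have $\|P_mV^{h,0}_h(1)P_n\|\leq e^{C\sqrt{m+n}}$, with $C$ locally bounded in $(c,h)$.
\end{lemma}
\begin{proof}
Let $\kappa=Q/\sqrt2$. On the Fock space of $[a_m,a_n]=m\delta_{m,-n}$ put $a_0=\lambda\in\CC$ and
$$L_n^\lambda=\tfrac12\sum_k:\!a_ka_{n-k}\!:+\,i\kappa na_n+\tfrac12\kappa^2\delta_{n,0}.$$
This is a Virasoro module of central charge $c$, and $(L^\lambda_n)^*=L^{\bar\lambda}_{-n}$. Let $\iota_\lambda$ be the canonical map into it from the Verma module of weight $(\lambda^2+\kappa^2)/2$. It is polynomial in $\lambda$ on each level. By the determinant formula of \cite{TK} it is bijective unless $\lambda=i(rb+s/b)/\sqrt2$ with $r,s\geq1$, so in particular for ${\rm Im}\,\lambda\leq0$. For real weights, $\langle\iota_{\bar\lambda}u,\iota_\lambda u'\rangle$ is the invariant form of the Verma module.

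Thus $\iota_\lambda$ is isometric for real $\lambda$. On a fixed level the reflection operator $R(\lambda)=\iota_\lambda\iota_{-\lambda}^{-1}$ is rational, unitary on $\RR$ and without poles in the upper half-plane. By the maximum principle it is a contraction there. For $\lambda\in i(0,\kappa]$ and $x=\iota_{-\lambda}u$ we have $\langle x,Rx\rangle=\|u\|^2\geq0$. So $0\leq R\leq1$, and
$$\|\iota_\lambda u\|^2=\|Rx\|^2\leq\langle x,Rx\rangle=\|u\|^2 .$$
Hence $\iota_\lambda$ defines a contraction on $\H_{(\lambda^2+\kappa^2)/2}$ for every $\lambda\in\RR\cup i(0,\kappa]$.

Choose such a $\lambda$ for the weight $h$, and put $\gamma=\bar\lambda-i\kappa$. The free vertex operator
$$X=\exp\Big(\gamma\sum_{n>0}a_{-n}/n\Big)\exp\Big(-\gamma\sum_{n>0}a_n/n\Big)$$
is the value at $1$ of a primary field of weight $\gamma^2/2+i\kappa\gamma=h$ from the module $L^{i\kappa}$ to the module $L^{\bar\lambda}$. By uniqueness, $V_h^{h,0}(1)=\iota_\lambda^*X\iota_{i\kappa}$. For one oscillator $\|e^{\zeta a^*}r^{a^*a}\|^2=e^{|\zeta|^2/(1-r^2)}$, and therefore
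$$\|e^{-\epsilon N}Xe^{-\epsilon N}\|\leq\exp\sum_{n>0}\frac{|\gamma|^2}{n(e^{2n\epsilon}-1)}\leq e^{|\gamma|^2/\epsilon}.$$
Optimizing in $\epsilon$ gives the claim with $C=2|\gamma|$.
\end{proof}

In particular $|g_n|\leq e^{2C\sqrt n}$. So the series for $G$ converges for $|1-z|<1$ and is continuous in $(c,h_1,h_2)$.

Let $\E$ be the Fr\'echet space of functions on $S^1$ with $\sum|\hat f_n|e^{a\sqrt{|n|}}<\infty$ for all $a$. This Gevrey class is an algebra and contains partitions of unity. It is stable under differentiation and under multiplication by functions analytic near the support. Let $\E(I)$ consist of its elements supported in $I$, and let $\D_h\subset\H_h$ be the intersection of the domains of all the $e^{a\sqrt N}$.

For $f\in\E(I)$ smear $V=V_h^{h,0}$ with $f$, using a fixed branch of the argument on $I$. Since $\sqrt m\leq\sqrt n+\sqrt{|m-n|}$, Lemma \ref{bound} shows that $V(f)$ maps $\D_0$ to $\D_h$, and that its formal adjoint maps $\D_h$ to $\D_0$. Both maps are jointly continuous in $f$ and the vector. Likewise $T(k)$ acts continuously on $\D_h$ for $k\in\E$.

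\begin{lemma}\label{local}
For real $k\in\E$ the orbits of $e^{itT(k)}$ are smooth in $\D_h$. For $f\in\E(I)$ the closure of $V(f)$ intertwines the actions of $\A(I')$ on $\H_0$ and $\H_h$.
\end{lemma}
\begin{proof}
Put $\ell(n)=\min(\sqrt{1+n},R)$ and $W=e^{a\ell(N)}$. With $j=n-m$,
$$|\ell(m)-\ell(n)|\leq\min\big(\sqrt{|j|},\,|j|/\sqrt{1+n}\big).$$
If $\ell(m)\neq\ell(n)$, then also $1+n\leq(1+|j|)\ell(m)\ell(n)$. By (\ref{linear}) and $|e^x-1|\leq|x|+x^2e^{|x|}$, the $(m,n)$ block of $WT(k)W^{-1}-T(k)$ has norm at most
$$C|\hat k_j|(1+|j|)^4\Big(a\sqrt{\ell(m)\ell(n)}+a^2e^{a\sqrt{|j|}}\Big).$$
As a form, this operator is thus bounded by $C_1a\,\ell(N)+C_2(a)$. Here $C_1$ is independent of $a$, and neither constant depends on $R$.

Let $u\in\D_h$ and take $a=a_0e^{-C_1|t|}$. In the derivative of $\|We^{itT(k)}u\|^2$ with respect to $|t|$, the term coming from the decrease of $a$ absorbs the one with $\ell(N)$. Gronwall's inequality gives a bound independent of $R$. As $a_0$ is arbitrary, the orbit is locally bounded in $\D_h$. The same holds for its derivatives, so it is smooth.

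If $k\in\E(I')$, then $T(k)$ commutes with $V(f)$ on $\D_0$. Differentiation now shows that $e^{-itT(k)}V(f)e^{itT(k)}u$ is constant. These unitaries generate $\A(I')$, so the closed graph of $V(f)$ is invariant under $x\oplus\pi_h(x)$ for all $x\in\A(I')$.
\end{proof}

Fix $h_1,h_2>0$ and write $V_j=V_{h_j}^{h_j,0}$. Realize $\rho=\pi_{h_1}\boxtimes\pi_{h_2}$ as in (\ref{product}), with $I_1,I_2$ short arcs centred at $i$ and $-i$. For $f\in\E(I_1)$ and $g\in\E(I_2)$, the operators
$$A_f=w_1^*\overline{V_1(f)},\qquad B_g=w_2^*\overline{V_2(g)}$$
are affiliated to the commuting algebras $\A(I_1)$ and $\A(I_2)$. Every $u\in\D_0$ lies in the domains of $A_f^*A_f$ and $B_g^*B_g$. Hence
$$\Psi(f,g;u)=A_fB_gu=B_gA_fu$$
is defined, and truncating the operators spectrally gives
\begin{equation}\label{four}
\langle\Psi(f',g';u'),\Psi(f,g;u)\rangle=\langle V_1(f)^*V_1(f')u',V_2(g')^*V_2(g)u\rangle .
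\end{equation}
So $\Psi$ is trilinear and continuous. By Fourier expansion it is a generalized function $\Psi(x,y;u)$ on $I_1\times I_2$, for test functions of our Gevrey class.

\begin{lemma}\label{total}
The vectors $\Psi(f,g;u)$ span a dense subspace.
\end{lemma}
\begin{proof}
Let $\M$ be the algebra of the upper half-circle. Its modular group $\sigma_t={\rm Ad}\,\Delta^{it}$ acts by dilations. We use Haagerup's $L^p$ spaces \cite{Terp}, so that $\H_0=L^2(\M)$, $\Omega=d^{1/2}$, and $\M'$ acts by right multiplication.

Let $A_n$ and $B_n$ be $A_f$ and $B_g$ multiplied by the spectral projections of their moduli for $[0,n]$. Then $B_n$ is right multiplication by some $b_n\in\M$. For $y\in\M$,
$$\|yd^{1/4}\|_4^2=\|\Delta^{1/4}y^*y\Omega\|\leq\|y^*y\Omega\| .$$
Taking $y=A_n-A_m$ shows that $A_nd^{1/4}$ converges in $L^4$ to some $\xi$ with $\xi d^{1/4}=A_f\Omega$. Similarly $d^{1/4}b_n\to\eta$, with $d^{1/4}\eta=B_g\Omega$.

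Let $x$ belong to the $*$-algebra generated by the $e^{iT(k)}$, with $k\in\E$ real and supported in the open upper half-circle. By Lemma \ref{local}, $\sigma_t(x)\Omega$ is continuous in $\D_0$. For large $|t|$ the operator $\sigma_t(x)$ is localized away from $I_1\cup I_2$. So $\Psi(f,g;\sigma_t(x)\Omega)$ is bounded in $t$. If $\chi$ is a Gaussian and $x_\chi=\int\chi(t)\sigma_t(x)dt$, H\"older's inequality gives
$$\int\chi(t+\tfrac i4)\,\Psi(f,g;\sigma_t(x)\Omega)\,dt=\lim_nA_nB_n\Delta^{1/4}x_\chi\Omega=\xi x_\chi\eta .$$

Suppose that $\zeta$ is orthogonal to all the $\Psi(f,g;u)$. The $x_\chi$ span a $\sigma$-weakly dense subspace of $\M$, so $\eta\zeta^*\xi=0$. Thus $(B_g\Omega)\zeta^*(A_f\Omega)=0$ for all $f,g$.

Now $V_1(z)\Omega=e^{zL_{-1}}v_{h_1}$ is holomorphic in the disc, so $v_{h_1}$ lies in the closed span of the $V_1(f)\Omega$. As $v_{h_1}$ is cyclic for $\pi_{h_1}(\M')$, the left supports of the $A_f\Omega$ have supremum $1$. The same holds for the right supports of the $B_g\Omega$. Hence $\zeta=0$.
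\end{proof}

\begin{proposition}\label{crossing}
There is a positive measure $\mu$ on $[0,\infty)$, finite on bounded sets, such that
$$\pi_{h_1}\boxtimes\pi_{h_2}\simeq\int^\oplus\pi_h\,d\mu(h),\qquad
z^{h_1+h_2}G(z)=\int\F_h(z)\,d\mu(h)\quad(0<z<1).$$
\end{proposition}
\begin{proof}
By the positivity theorem, $\rho$ has the form (\ref{dint}). For real $k\in\E(I_2')$ its stress-energy operator is $w_1^*T(k)w_1$. This commutes strongly with $B_g$, and we know its action on $A_fu$. The same holds with the indices exchanged. A partition of unity therefore gives, weakly on $C^\infty(L_0)$,
\begin{equation}\label{ward}
L_n\Psi(x,y;u)=\mathsf d_n\Psi(x,y;u)+\Psi(x,y;L_nu),
\end{equation}
where $\mathsf d_n=x^{n+1}\partial_x+y^{n+1}\partial_y+(n+1)(h_1x^n+h_2y^n)$.

Project onto the lowest weight vectors with $h$ in a bounded set. The equations with $n=-1,0$ show that the projection of $\Psi(x,y;\Omega)$ has the form
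$$h\mapsto(y-x)^{h-h_1-h_2}\,v_h\otimes\varphi(h),\qquad\varphi(h)\in\K_h .$$
For $u$ of finite energy, (\ref{ward}) expresses all components of $\Psi(x,y;u)$ by differential operators applied to this one. They therefore lie in $\H_h\otimes\varphi(h)$. By Lemma \ref{total}, $\K_h=\CC\varphi(h)$ almost everywhere. This proves the first claim, with $d\mu=\|\varphi\|^2dm$. It also shows that, level by level, the fibre of $\Psi(x,y;\Omega)$ is
$$e^{xL_{-1}}V^{h,h_1}_{h_2}(y-x)v_{h_1}\otimes\varphi(h).$$

We compute $\langle\Psi(x',y';\Omega),\Psi(x,y;\Omega)\rangle$ in two ways, near a point $x=\bar y=e^{i\theta}$, $x'=\bar y'=e^{i\theta'}$ with $\theta\neq\theta'$. By M\"obius covariance, every contribution is a fixed nonvanishing analytic prefactor times a function of
$$z=\frac{(x-y)(x'-y')}{(x-y')(x'-y)} .$$

First decompose each $\H_h$ under the M\"obius group. A summand of lowest weight $l$ contributes a nonnegative multiple of
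$$z^l\,{}_2F_1(l+h_2-h_1,\,l+h_2-h_1;\,2l;\,z),$$
read as $1$ if $l=0$. To see that the branch is the principal one, insert $r^{L_0}$ with $0<r\leq1$. At our base point this replaces $z$ by
$$4r\sin\theta\sin\theta'/|1-re^{i(\theta+\theta')}|^2,$$
which stays in $(0,1)$. These hypergeometric series have nonnegative coefficients and add up formally to $\F_h$. Smearing with nonnegative functions of small support and using Tonelli's theorem, we obtain $\int\F_h(z)d\mu(h)$, which is in particular finite.

Next use the right side of (\ref{four}), and insert $r^{L_0}$ there. The resulting power series in $r$ is the expansion of the vacuum block. Its argument $1-z$ stays small for all $r\in[0,1]$, because the arcs are short. Since $G$ converges, letting $r\to1$ gives a nonzero constant times $z^{h_1+h_2}G(z)$.

The cross-ratio of the base point can be arbitrarily close to $1$. So the integral converges on all of $(0,1)$, and the identity extends by analyticity. We absorb the constant into $\mu$.
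\end{proof}

Thus $z^{h_1+h_2}G(z)=\int z^Ed\nu(E)$, where $\nu$ is the sum over $n$ of the translates of $F_n\mu$ by $n$. As $F_0=1$, the measure $\nu$ determines $\mu$, successively on the intervals $[n,n+1)$.

To compute $\mu$ we first assume that the parameters are {\it generic}:
$$b^2\notin{\mathbb Q},\qquad p_1,\ p_1+p_2\notin\tfrac12(\ZZ b+\ZZ b^{-1}).$$
Let $Z=\pm\frac12(\NN b+\NN b^{-1})$, a discrete set that meets $i\RR$ only at $0$. Fix $\beta\in\{b,b^{-1}\}$, and put $p_0=p_1-\beta/2$, $h_0=h(p_0)$ and
$$a(p)=\frac{\Gamma(2\beta p)\,\Gamma(\beta(Q+2p))}{\prod_{\pm,\pm}\Gamma\big(\beta(\frac Q2+p\pm p_1\pm p_2)\big)} .$$
Let $\tilde\F_h=\sum\tilde F_n(h)z^{h+n}$ be the block with weights $h_0,h_2,h_2,h(p_1+\beta/2)$ at $0,z,1,\infty$, normalized by $\tilde F_0=1$. Its coefficients too are rational, with poles only at Kac weights. A superscript $[n]$ denotes truncation to the levels below $n$. We regard functions of $z$ as functions of $t=-\log z$.

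\begin{proposition}\label{W}
There is a linear operator $\W$ on germs of holomorphic functions at the points $\tau>0$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\W(z^{h_1+h_2}G)=0$.
\item[\rm(ii)] There is a constant $C$ such that, for large $\tau$ and $f$ holomorphic on the disc $|t-\tau|\leq\tau/2$, we have $|\W f(\tau)|\leq e^{C\tau}\sup|f|$.
\item[\rm(iii)] Given a compact set $X\subset\CC\setminus Z$ and $R>0$, for all large $n$
$$\W\F^{[n]}_{h(p)}=\sum_\pm a(\pm p)\,\tilde\F^{[n]}_{h(\beta/2\pm p)}+O(e^{-R\tau})\qquad(\tau\to\infty),$$
uniformly for $p\in X$.
\end{itemize}
\end{proposition}
\begin{proof}
With $\vartheta=y\partial_y$ and $\Phi=(-y)^{\beta(Q/2-p_0)}\phi$, equation (\ref{bpz}) becomes
\begin{equation}\label{pde}
\vartheta(\vartheta-2\beta p_0)\phi=(c_1\vartheta+c_2\partial_t+c_3)\phi .
\end{equation}
The $c_j$ are polynomials without constant term in $\frac y{y-z}$ and $\frac y{y-1}$, and $c_2=\beta^2(\frac y{y-z}-\frac y{y-1})$. We solve (\ref{pde}) with $\phi|_{y=0}=z^{-h_1-h_2}f$. The estimates will also allow an inhomogeneous term that vanishes at $y=0$.

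{\it Solution near $y=0$.} In the variables $u=y/z$ and $t$ the equation keeps its form, and its coefficients are bounded for $|u|\leq\frac12$, $|z|\leq\frac32$. Write $\phi=\sum u^k\phi_k(t)$ on a small disc. We use the Nagumo norms $\|g\|_k=\sup d(t)^k|g(t)|$, where $d(t)$ is the distance to the boundary. They satisfy $\|g'\|_{k+1}\leq e(k+1)\|g\|_k$. Since $2\beta p_0\notin\ZZ$, the $\phi_k$ are uniquely determined, and
$$\|\phi_k\|_k\leq C\sum_{j=1}^k2^j\|\phi_{k-j}\|_{k-j}+C2^k\varepsilon,$$
where $\varepsilon$ bounds the inhomogeneous term. So the series converges for $|u|\leq u_0$ on the disc of half the radius. For discs of a fixed radius the bound is uniform.

{\it Continuation.} Let $\log(-y)=x(s,t)$, $0\leq s\leq1$, be a path, affine in $s$ and in $t$, along which $\partial_tx$ and the $c_j$ are bounded. Then $Y=(\phi,\vartheta\phi)$ satisfies
$$\partial_sY=(\partial_sx)(M_0+M_1\partial_t)Y,$$
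with $M_0,M_1$ bounded and $M_1$ strictly lower triangular. Two adjacent factors $M_1\partial_t$ give zero, so the $n$-th Picard iterate contains at most $(n+1)/2$ derivatives. If the radius of the $t$-disc is decreased by $r$, Cauchy's estimate bounds the solution operator by
\begin{equation}\label{picard}
\sum_n\frac{(C\sup|\partial_sx|)^n}{n!}\Big(1+\frac nr\Big)^{(n+1)/2}<\infty .
\end{equation}
The iteration also works for $s$ in a complex neighbourhood of $[0,1]$, so it gives the analytic continuation of $\phi$. Inhomogeneous terms are handled by Duhamel's formula.

Continue $\phi$ along the negative axis to $y=-2$, and then along $y=-2e^{i\theta}$. Define
$$\W f=C_0\,z^{h_0+h_2}\int_0^{2\pi}(2e^{i\theta})^{-2\beta p_1}\big[\phi(\theta+2\pi)-\phi(\theta)\big]\,d\theta,$$
where the constant $C_0\neq0$ is fixed below.

{\it Proof of} (ii). For complex $t$ let $x$ run linearly through the points
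$$\log u_0-t,\quad \log2-t,\quad-\log2,\quad\log2,\quad\log2+4\pi i .$$
For large $\re t$ the $c_j$ are uniformly bounded on this path; on its second segment, the {\it neck}, both $|y|$ and $|z/y|$ are at most $\frac12$. On each segment $|\partial_sx|\leq C\tau$, and we may take $r=\tau/10$. Then (\ref{picard}) is at most $e^{C'\tau}$.

{\it Proof of} (i). Since $c_2$ vanishes at $z=1$, the equation for $(1-z)^{2h_2}\phi$ has holomorphic coefficients there. For $f=z^{h_1+h_2}G$ its initial value is holomorphic at $z=1$, and so, by the above, is its solution along the whole path.

By uniqueness, the expansion of this solution in $1-z$ is the five-point block in which the fields at $z$ and $1$ fuse to the vacuum module. Each coefficient of that block is $\langle v_{h_1},\psi(y)v_{h_0}\rangle$ with a normally ordered differential polynomial in the stress-energy tensor inserted at $1$. By the Ward identities it equals $(-y)^{\beta(Q/2-p_0)}$ times a rational function of $y$. So $\phi$ is single valued on $|y|=2$. Thus $\W f$ vanishes near $z=1$, and hence on $(0,1)$.

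{\it Proof of} (iii). Put $h=h(p)$ and $h_\pm=h(\beta/2\pm p)$. Consider the formal solutions
\begin{align*}
\Phi^{\rm I}&=\langle v_{h_1},V^{h_1,h}(1)\,V^{h,h_1}(z)\,\psi(y)\,v_{h_0}\rangle,\\
\Phi^{\rm II}_\pm&=\langle v_{h_1},V^{h_1,h}(1)\,\psi(y)\,V^{h_\pm,h_0}(z)\,v_{h_0}\rangle,\\
\Phi^{\rm III}_{\pm,\epsilon}&=\langle v_{h_1},\psi(y)\,V^{h(\beta/2+\epsilon p_1),h_\pm}(1)\,V^{h_\pm,h_0}(z)\,v_{h_0}\rangle ,
\end{align*}
where $\epsilon=\pm1$ and every $V$ has weight $h_2$. For $p\notin Z$ we can apply (\ref{braid}). It gives
$$\Phi^{\rm I}=\sum_\pm B(p_0,\pm p)\,\Phi^{\rm II}_\pm,\qquad
\Phi^{\rm II}_\pm=\sum_\epsilon B(\mp p-\tfrac\beta2,\epsilon p_1)\,\Phi^{\rm III}_{\pm,\epsilon}.$$
The first identity holds at each level $j$ of the module of weight $h$, the second at each level $m$ of the module of weight $h_\pm$. Apart from fixed powers of $y$ and $z$, the series $\Phi^{\rm II}_\pm$ is a double series in $y^j(z/y)^m$. Each of its rows and columns converges in the unit disc.

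We build an approximate solution. Up to the midpoint of the neck, where $|y|=|z|^{1/2}$, take the terms of $\Phi^{\rm I}$ with $j<n$. Their initial value is exactly the one for $f=\F_h^{[n]}$. Beyond the midpoint take the terms of $\sum_\pm B(p_0,\pm p)\Phi^{\rm II}_\pm$ with $m<n$.

On the first part, expand the coefficients of (\ref{pde}) in $y$ at fixed $u$. On the second part, expand them in $z/y$ at fixed $y$. In both cases all orders below $n$ cancel. The errors in the equation are therefore
$$O\big(e^{C_X\tau}\max(|y|,|z|)^n\big)\qquad\text{and}\qquad O\big(e^{C_X\tau}|z/y|^n\big),$$
where $C_X$ comes from the fixed powers and does not depend on $n$. At the midpoint both approximations contain the terms with $j,m<n$, so their Cauchy data differ by $O(e^{C_X\tau}|z|^{n/2})$. By the estimates for (ii), the true and the approximate solution differ on $|y|=2$ by $O(e^{(C+C_X-n/4)\tau})$.

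On that circle the terms with $\epsilon=-1$ contribute single valued functions to $\phi$. Those with $\epsilon=1$ contribute $(-y)^{2\beta p_1}$ times power series in $1/y$, whose constant terms form $z^{-h_0-h_2}\tilde\F^{[n]}_{h_\pm}$. The integral defining $\W$ extracts these constant terms, with the nonzero factor $2\pi(e^{4\pi i\beta p_1}-1)$. Finally,
$$B(p_0,p)\,B(-p-\tfrac\beta2,p_1)=\Gamma(1-2\beta p_0)\,\Gamma(2\beta p_1)\,a(p),$$
so (iii) holds for a suitable $C_0$.
\end{proof}

We shall exploit (i) through Cauchy transforms. For a compactly supported distribution $\lambda$ on $\CC$ put $C_\lambda(w)=\lambda\big((\cdot-w)^{-1}\big)$. For very negative $\re w$ this equals $\int_0^\infty e^{\tau w}\lambda(e^{-\tau\,\cdot})\,d\tau$. Hence:
\begin{itemize}
\item[(L)] if $\lambda(e^{-\tau\,\cdot})=O(e^{-R\tau})$, then $C_\lambda$ continues holomorphically from the far left to the half-plane $\re w<R$.
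\end{itemize}
For $\sigma>0$ let $\Pi_\sigma=\{h(q):|\re q|\leq\sigma\}$. This is a closed region bounded by a parabola, and positive translations move it into its interior. Its complement in any left half-plane is connected.

Note also that any part of $\nu$ carried by $[L,\infty)$ contributes only $O(e^{(C-L/2)\tau})$ to (i), by (ii). For a given $R$ we may thus discard all large weights and levels.

\begin{lemma}\label{below}
For generic parameters, the restriction of $\mu$ to $[0,Q^2/4)$ is carried by $D=D(h_1,h_2)$.
\end{lemma}
\begin{proof}
Take $\beta=b$. Then $a$ is holomorphic for $\re p>0$, and its positive zeros are exactly the positive $q_n$. Let $\mu'$ be the restriction of $\mu$ to the complement of $D$, and $\nu'$ the corresponding part of $\nu$. Suppose that the lowest point of the support of $\mu'$ is $h_*=h(p_*)$ with $p_*>0$. Then $\nu'=\mu'$ near $h_*$. Put $\sigma=p_*+\re b/2$ and $w_*=h(p_*+b/2)\in\partial\Pi_\sigma$, and fix $R>|w_*|$.

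By (iii), an atom at $h(q_n)\in D$ contributes to (i) only powers $z^w$ with $w\in h(b/2-q_n)+\NN$. These exponents are interior to $\Pi_\sigma$.

For the rest we need $\W z^E$ with $E$ near a bounded interval $[h_*,L]$. By triangularity, $z^E=\sum_kr_k(E)\F_{E+k}$ to any finite order, with $r_k$ rational and $r_0=1$. Away from a discrete set of $E$, (ii) and (iii) therefore express $\W z^E$, up to $O(e^{-R\tau})$, as a finite sum of powers $z^w$, where
$$w=h(b/2\pm p)+m,\qquad h(p)=E+k,\qquad k,m\in\NN .$$
For $E\in[h_*,L]$ all these exponents are interior to $\Pi_\sigma$, with one exception: that of the term $a(p)z^{h(p+b/2)}$ at $p=p_*$.

Near each of the finitely many excluded values of $E$, we represent the entire function $E\mapsto\W z^E$ by Cauchy's formula on a small circle, where the expansion is valid. If $h_*$ itself is excluded, we first subtract the term $a(p)z^{h(p+b/2)}$, which is holomorphic there.

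Integrating against $\nu'$, we obtain a compactly supported measure $\lambda=\lambda_1+\lambda_2$ with $\lambda(e^{-\tau\,\cdot})=O(e^{-R\tau})$. Here $\lambda_2$ is supported in the interior of $\Pi_\sigma$. The measure $\lambda_1$ is the image under $p\mapsto h(p+b/2)$ of $a(p)\,d\mu'$, restricted to a neighbourhood of $h_*$. It lives on a smooth arc in $\Pi_\sigma$ ending at $w_*$.

A small disc around $w_*$, with this arc removed, is connected and meets the exterior of $\Pi_\sigma$. By (L), $C_\lambda$ agrees almost everywhere on the disc with a holomorphic function. Applying $\bar\partial$ gives $\lambda=0$ on the disc, that is, $a\,d\mu'=0$ near $h_*$. But $\mu'$ gives no mass to the zeros of $a$. So $\mu'$ vanishes near $h_*$, a contradiction.
\end{proof}

\begin{proposition}\label{density}
Let
$$m_0(p)=\frac{\prod_{\pm,\pm,\pm}\Gamma_b(\frac Q2\pm p\pm p_1\pm p_2)}{\Gamma_b(2p)\,\Gamma_b(-2p)} .$$
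For generic parameters, $\mu$ is a nonzero multiple of the measure $\mu_0$ given by
$$\int\varphi\,d\mu_0=\int_0^\infty\varphi(h(i\omega))\,m_0(i\omega)\frac{d\omega}{2\pi}+\sum_{q_n>0}\varphi(h(q_n))\mathop{\rm Res}_{p=q_n}m_0 .$$
\end{proposition}
\begin{proof}
Let $\beta$ be either $b$ or $b^{-1}$. By genericity $a$ has no zeros on $i\RR$, and its only pole there is a simple one at $0$. For large $L$ define the distribution
$$\lambda(\varphi)=\int_{h(p)\leq L}\sum_\pm a(\pm p)\,\varphi\big(h(\beta/2\pm p)\big)\,d\mu ,$$
in which the two poles at $p=0$ cancel. By Lemma \ref{below}, it is supported on $\partial\Pi_{\re\beta/2}$ together with finitely many points. Its support contains no Kac weight.

Both sides of (iii) are holomorphic at $p=0$, so by the maximum principle (iii) holds uniformly there too. Given $R$, we conclude from (i) and (L) that, for large $L$ and $n$,
$$\sum_{k<n}C_{\tilde F_k\lambda}(w-k)$$
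continues holomorphically to $\re w<R$.

We claim that $C_\lambda$ does so too. Suppose that it continues to $\re w<x$. The function $C_{\tilde F_k\lambda}-\tilde F_kC_\lambda$ is rational, with poles only at Kac weights. These lie outside $\Pi_{\re\beta/2}$, at points where $C_{\tilde F_k\lambda}$ is holomorphic anyway. So every $C_{\tilde F_k\lambda}$ continues to $\re w<x$. The displayed sum then shows that $C_\lambda$ continues to $\re w<\min(x+1,R)$. The claim follows by induction.

Now put $H(s)=(2s+\beta)\,C_\lambda(h(s+\beta/2))$, so that
$$H(s)=\int_{h(p)\leq L}\sum_\pm a(\pm p)\Big[\frac1{s\mp p}+\frac1{s+\beta\pm p}\Big]d\mu .$$
Let $H^+$ be defined in the same way from the continuation of $C_\lambda$. For large $R$ it is holomorphic on any prescribed bounded region, and it equals $H$ for $\re s>0$. Both $H$ and $H^+$ are odd under $s\mapsto-s-\beta$.

Consider also the odd function
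$$M(s)=\int_{h(p)\leq L}\sum_\pm\frac{d\mu}{s\mp p}.$$
Then $H-aM$ is holomorphic near $i\RR$. This includes the point $s=0$, because the polar part of $a$ contributes zero to $\sum_\pm\frac{a(\pm p)-a(s)}{s\mp p}$. Dividing by $a$, we see that $M$ continues from the right across $i\RR$ to a holomorphic function $M^+$ with $M^+(0)=0$. The jump of $M$ across the axis is thus the even holomorphic function
$$m(s)=M^+(s)+M^+(-s),\qquad m(0)=0 .$$
By Stieltjes inversion, $d\mu=m(i\omega)\,d\omega/2\pi$ on $[Q^2/4,\infty)$. In particular $m$ does not depend on $L$.

Just to the left of the axis we have $am=H^+-H$. Hence $am$ continues meromorphically to the strip $-\re\beta\leq\re s\leq0$, and it is odd in $q=s+\beta/2$. By (\ref{shift}), the function $am_0$ is odd in $q$ as well:
\begin{equation}\label{am0}
a(s)m_0(s)={\rm const}\cdot q\;\frac{\prod_{\pm,\pm,\pm}\Gamma_b(\frac{Q+\beta}2\pm q\pm p_1\pm p_2)}{\Gamma_b(\beta+2q)\,\Gamma_b(\beta-2q)} .
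\end{equation}
So $\chi=m/m_0$ is even and invariant under $s\mapsto-s-\beta$.

Take $\beta=b$. In the closed strip, the only zeros of (\ref{am0}) are simple ones at $q=0,\pm b/2$, and $am$ vanishes at these points. By the formula for $H$, the only possible poles of $am$ in the strip are simple ones at $s=-q_n$ and $s=q_n-b$, with $q_n>0$. These points are distinct by genericity, and (\ref{am0}) has poles at all of them. Thus $\chi$ is holomorphic on the closed strip, and it extends to an entire function of period $b$.

Taking $\beta=b^{-1}$ shows that $\chi$ also has period $b^{-1}$. The two periods generate either a lattice or a dense subgroup of $\RR$. In both cases $\chi$ is constant.

Finally, for $\beta=b$ the residue of $am$ at $-q_n$ is $-a(-q_n)\,\mu(\{h(q_n)\})$, and $a(-q_n)\neq0,\infty$ by genericity. Since $m$ is even, $\mu(\{h(q_n)\})$ is the residue of $m$ at $q_n$. So $\mu=\chi\mu_0$, and $\chi\neq0$ because $\mu\neq0$.
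\end{proof}

It remains to remove the genericity assumption. We first check that $\mu_0$ extends continuously, in the vague topology, to all parameters.

If $q_n>0$, then $q_n+n/b<Q/2$, so the pole of $\Gamma_b$ at $-n/b$ is simple. The mass of the corresponding atom is the residue at this pole, times six values of $\Gamma_b$ at positive arguments, times
$$\Gamma_b(-2q_n-n/b)/\Gamma_b(-2q_n).$$
By (\ref{shift}), this ratio is a nonvanishing elementary factor times the product of $\Gamma(-(2q_n+j/b)/b)$ over $1\leq j\leq n$. All these arguments lie in $(-1,0)$. So the mass extends continuously and stays nonzero as long as $q_n>0$. It tends to $0$ with $q_n$, because $\Gamma_b(x-n/b)$ has a simple pole at $x=0$ while $1/\Gamma_b(2q_n)$, the remaining factor of the residue, vanishes there.

The density $m_0(i\omega)$ is continuous in the parameters and nonzero for $\omega>0$. It is locally uniformly bounded near $\omega=0$, since a pair of poles $\pm q_n$ approaching $0$ only produces the factor $\omega^2/(\omega^2+q_n^2)$. This proves the continuity of $\mu_0$.

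Now approximate arbitrary $(c,h_1,h_2)$ by generic parameters. The functions $G$ converge, so by the continuity theorem for Laplace transforms the measures $\nu$ converge vaguely. The measures $\nu_0$ formed in the same way from $\mu_0$ also converge, to a nonzero limit, because the supports stay away from $h=0$. Hence $\nu$ is proportional to $\nu_0$ in the limit, and so $\mu$ is proportional to $\mu_0$. Together with Proposition \ref{crossing} this gives the fusion rules.

\begin{theorem}\label{fusion}
For all $c>1$ and $h_1,h_2>0$,
$$\pi_{h_1}\boxtimes\pi_{h_2}\simeq\int^\oplus_{[\frac{c-1}{24},\infty)}\pi_h\,dh\ \oplus\bigoplus_{h\in D(h_1,h_2)}\pi_h .$$
\end{theorem}

{\it Remark.} The square of a sector with finite statistics is a finite direct sum. So all these $\pi_h$ have infinite statistics, as was expected in \cite{Re} and proved in part in \cite{Ca}.

\section{Proof of the Accumulation}

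Let $\B$ be a two-dimensional conformal net with $c>1$ and no extra left currents. Assume that $L_0$ is diagonalizable, and let $\Sigma$ be the closure of the set of left weights.

Choose bounded intervals $\tilde I_1<\tilde I_2$ of the left lightray, and intervals $I_j$ with closure in $\tilde I_j$. Realize $\rho=\pi\boxtimes\pi$ on $\H_0$ as in (\ref{product}). Let $\H^\infty$ be the space of bounded sequences in $\H$ modulo null sequences, with the norm $\limsup_n\|\zeta_n\|$. Bounded operators on $\H$ act on it termwise.

\begin{lemma}\label{limit}
There is a linear isometry $S:\H_0\to\H^\infty$ such that $S\rho(x)=\pi(x)S$ for all $x$ localized in sufficiently short intervals of $S^1$. If $S\zeta=[\zeta_n]$ and $S\zeta'=[\zeta_n']$, then $\langle\zeta_n,\zeta'_n\rangle\to\langle\zeta,\zeta'\rangle$.
\end{lemma}
\begin{proof}
On the orthogonal complement of $\ker\bar L_0=\H_0$ the translations have absolutely continuous spectrum. So $\bar U(-n)$ converges weakly to the projection $e$ onto $\H_0$.

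Fix an interval $J$, and let $B_j\in\B(\tilde I_j\times J)$. By (b) and Haag duality, $A_j=w_j^*B_j|_{\H_0}$ belongs to $\A(\tilde I_j)$. For $u\in\H_0$ put
$$\Psi_n(B_1,B_2,u)=B_1\,\bar U(-n)B_2\bar U(n)\,u .$$
For large $n$ the two operators are spacelike separated. Hence, for two such triples,
\begin{align*}
\langle\Psi_n',\Psi_n\rangle&=\langle u',B_1'^*B_1\,\bar U(-n)\,B_2'^*B_2u\rangle\\
&\longrightarrow\langle u',B_1'^*B_1\,e\,B_2'^*B_2u\rangle=\langle A_1'A_2'u',A_1A_2u\rangle .
\end{align*}
By (d), the vectors $A_1A_2u$ span a dense subspace, even if we allow only $B_j\in\B(I_j\times J)$. So $A_1A_2u\mapsto[\Psi_n]$ extends to an isometry $S$, and scalar products converge as claimed.

Let $x\in\A(\tilde I_j)$. Both $\rho(x)$ and $\pi(x)$ act on our vectors by replacing $B_j$ with $\pi(x)B_j$. Next let $x$ be localized away from $I_1\cup I_2$, and take $B_j\in\B(I_j\times J)$. Then both act by replacing $u$ with $xu$. Every sufficiently short interval falls under one of these cases.
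\end{proof}

The lemma only concerns local operators. The cutting construction turns it into a statement about weights.

\begin{proposition}\label{weights}
Let $h_*$ belong to the support of the measure in the decomposition {\rm(\ref{dint})} of $\pi\boxtimes\pi$. If $h_*\notin\NN$, or if $0$ is an isolated point of $\Sigma$, then $h_*\in\Sigma$.
\end{proposition}
\begin{proof}
Suppose not. Choose a compact interval $X$ with $h_*$ in its interior, disjoint from $\Sigma$, and in the first case also from $\NN$. In $\rho$ there is a unit vector $\zeta$ with $L_1\zeta=L_2\zeta=0$ whose $L_0$-spectrum lies in the interior of $X$. Let $S\zeta=[\zeta_n]$.

By Lemmas \ref{cut} and \ref{limit},
$$\langle\zeta_n,e^{isL_0}\zeta_n\rangle\to\langle\zeta,e^{isL_0}\zeta\rangle\qquad(s\in\RR).$$
By L\'evy's theorem the spectral measures converge weakly. Changing $\zeta_n$ by a null sequence, we may assume that it lies in the spectral subspace $\H_X$ of $L_0$ for $X$.

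Let $k$ be real and smooth with small support. By (\ref{linear}), $\|T(k)^2\zeta_n\|$ is bounded. So the difference quotients of $e^{isT(k)}\zeta_n$ converge uniformly in $n$, and $ST(k)\zeta=[T(k)\zeta_n]$. A partition of unity now gives
$$L_1\zeta_n\to0,\qquad L_2\zeta_n\to0 .$$

Since $X\cap\Sigma=\emptyset$, the space $\H_X$ is a direct sum of levels $P_m\H_h$ with $1\leq m\leq\max X$. By our hypothesis, the nonzero $h$ that occur lie in a compact subset of $(0,\infty)$. The modules are irreducible, so none of these levels contains a nonzero vector killed by both $L_1$ and $L_2$. The Gram matrices are continuous in $h$. By compactness there is therefore an $\epsilon>0$ with
$$\|L_1\xi\|^2+\|L_2\xi\|^2\geq\epsilon\|\xi\|^2\qquad(\xi\in\H_X).$$
This contradicts $\|\zeta_n\|\to1$.
\end{proof}

If $h_1,h_2>0$ are left weights, then $\pi\boxtimes\pi$ contains $\pi_{h_1}\boxtimes\pi_{h_2}$. By Theorem \ref{fusion} and Proposition \ref{weights}, $\Sigma$ contains the noninteger points of $[Q^2/4,\infty)\cup D(h_1,h_2)$. Being closed, it contains the whole half-line. If $0$ is isolated in $\Sigma$, it also contains all of $D(h_1,h_2)$. The points in (\ref{D}) depend continuously on the weights, so these conclusions extend to all nonzero $h_1,h_2\in\Sigma$.

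Suppose finally that $0$ is not isolated. Let $\Sigma'$ be the closed set of $\alpha\in[0,Q/2]$ with $\alpha(Q-\alpha)\in\Sigma$. It has arbitrarily small positive elements. It also contains the sum of any two of its elements, if that sum is below $Q/2$ and has noninteger weight. Taking multiples of small elements shows that $\Sigma'$ contains an interval $[0,\epsilon]$. Any interval $[0,\alpha]\subset\Sigma'$ with $\alpha<Q/2$ can then be prolonged, so $\Sigma'=[0,Q/2]$. We have proved our main result.

\begin{theorem}\label{main}
Let $\B$ be a two-dimensional conformal net with left central charge $c>1$, diagonalizable $L_0$ and no extra left currents. Let $\Sigma$ be the closure of its set of left weights. Then for all nonzero $h_1,h_2\in\Sigma$,
$$\Big[\frac{c-1}{24},\infty\Big)\cup D(h_1,h_2)\subset\Sigma .$$
If $0$ is not isolated in $\Sigma$, then $\Sigma=[0,\infty)$.
\end{theorem}

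Call the net {\it compact} if $L_0+\bar L_0$ has compact resolvent. Then every left weight is the left weight of a primary, and only finitely many primaries have $h+\bar h$ below a given bound. So infinitely many primaries with bounded $h$ must have unbounded spin. Note also that an extra left current gives a primary of twist zero. This yields the following alternative.

\begin{corollary}\label{spin}
For a compact two-dimensional conformal net with left central charge $c>1$, one of the following holds.
\begin{itemize}
\item[\rm1.] It has extra left currents.
\item[\rm2.] All its left weights are zero.
\item[\rm3.] Every $h\geq\frac{c-1}{24}$ is a limit of left weights of primaries whose spins tend to infinity. For nonzero $h_1,h_2\in\Sigma$, every point of $D(h_1,h_2)$ is such a limit or is itself a left weight.
\end{itemize}
In particular, if there is any primary other than the vacuum, the infimum of the twists of such primaries is at most $\frac{c-1}{12}$.
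\end{corollary}

\begin{thebibliography}{99}

\bibitem{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie: Virasoro conformal blocks and modular functor from Liouville CFT. arXiv:2610.03540.

\bibitem{BPZ} A. A. Belavin, A. M. Polyakov, A. B. Zamolodchikov: Infinite conformal symmetry in two-dimensional quantum field theory. Nucl. Phys. B {\bf 241} (1984).

\bibitem{BS} D. Buchholz, H. Schulz-Mirbach: Haag duality in conformal quantum field theory. Rev. Math. Phys. {\bf 2} (1990).

\bibitem{Ca} S. Carpi: On the representation theory of Virasoro nets. Commun. Math. Phys. {\bf 244} (2004).

\bibitem{CW} S. Carpi, M. Weiner: On the uniqueness of diffeomorphism symmetry in conformal field theory. Commun. Math. Phys. {\bf 258} (2005).

\bibitem{CGMP} S. Collier, Y. Gobeil, H. Maxfield, E. Perlmutter: Quantum Regge trajectories and the Virasoro analytic bootstrap. JHEP {\bf 05} (2019) 212.

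\bibitem{CLWY} S. Collier, Y.-H. Lin, Y. Wang, X. Yin: Modular bootstrap revisited. JHEP {\bf 09} (2018) 061.

\bibitem{FKPS} A. L. Fitzpatrick, J. Kaplan, D. Poland, D. Simmons-Duffin: The analytic bootstrap and AdS superhorizon locality. JHEP {\bf 12} (2013) 004.

\bibitem{Fr} K. Fredenhagen: Product of states. In: {\it Groups and Related Topics}, Kluwer, 1992.

\bibitem{FRS} K. Fredenhagen, K.-H. Rehren, B. Schroer: Superselection sectors with braid group statistics and exchange algebras II. Rev. Math. Phys., special issue (1992).

\bibitem{Ga} D. Gaiotto: Open Verlinde line operators. arXiv:1404.0332.

\bibitem{GW} R. Goodman, N. R. Wallach: Projective unitary positive-energy representations of Diff$(S^1)$. J. Funct. Anal. {\bf 63} (1985).

\bibitem{ILT} N. Iorgov, O. Lisovyy, J. Teschner: Isomonodromic tau-functions from Liouville conformal blocks. Commun. Math. Phys. {\bf 336} (2015).

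\bibitem{KL} Y. Kawahigashi, R. Longo: Classification of two-dimensional local conformal nets with $c<1$ and 2-cohomology vanishing for tensor categories. Commun. Math. Phys. {\bf 244} (2004).

\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger: Multi-interval subfactors and modularity of representations in conformal field theory. Commun. Math. Phys. {\bf 219} (2001).

\bibitem{KZ} Z. Komargodski, A. Zhiboedov: Convexity and liberation at large spin. JHEP {\bf 11} (2013) 140.

\bibitem{Ku} Y. Kusuki: Light cone bootstrap in general 2D CFTs and entanglement from light cone singularity. JHEP {\bf 01} (2019) 025.

\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner: Conformal covariance and the split property. Commun. Math. Phys. {\bf 357} (2018).

\bibitem{PQvR} S. Pal, J. Qiao, B. C. van Rees: Universality of the microcanonical entropy at large spin. Preprint, 2025.

\bibitem{PQR} S. Pal, J. Qiao, S. Rychkov: Twist accumulation in conformal field theories: a rigorous approach to the lightcone bootstrap. Commun. Math. Phys. {\bf 402} (2023).

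\bibitem{PT} B. Ponsot, J. Teschner: Liouville bootstrap via harmonic analysis on a noncompact quantum group. arXiv:hep-th/9911110.

\bibitem{vR} B. C. van Rees: Theorems for the lightcone bootstrap. Preprint, 2024.

\bibitem{Re} K.-H. Rehren: A new view of the Virasoro algebra. Lett. Math. Phys. {\bf 30} (1994).

\bibitem{RT} K.-H. Rehren, H. R. Tuneke: Fusion rules for the continuum sectors of the Virasoro algebra with $c=1$. arXiv:math-ph/0007011.

\bibitem{Terp} M. Terp: {\it $L^p$ spaces associated with von Neumann algebras}. Notes, University of Copenhagen, 1981.

\bibitem{Te} J. Teschner: On the Liouville three-point function. Phys. Lett. B {\bf 363} (1995).

\bibitem{TK} A. Tsuchiya, Y. Kanie: Fock space representations of the Virasoro algebra. Intertwining operators. Publ. RIMS {\bf 22} (1986).

\bibitem{Wa} A. Wassermann: Operator algebras and conformal field theory III. Invent. Math. {\bf 133} (1998).

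\bibitem{W06} M. Weiner: Conformal covariance and positivity of energy in charged sectors. Commun. Math. Phys. {\bf 265} (2006).

\bibitem{W17} M. Weiner: Local equivalence of representations of Diff$^+(S^1)$ corresponding to different highest weights. Commun. Math. Phys. {\bf 352} (2017).

\end{thebibliography}

\end{document}
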